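# Word measures on finite groups determine automorphic orbits

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that two words in a free group that induce the same measure on every finite group differ by an automorphism. This settles the conjecture of Amit–Vishne and Shalev. We prove the same statement for arbitrary finite tuples of words.

## 1. Introduction

Let $F$ be a free group of finite rank, with profinite completion $\widehat F$. A tuple $\mathbf u\in F^m$ induces a probability measure on $Q^m$ for each finite group $Q$: the distribution of its image under a uniformly random homomorphism $F\to Q$.

Amit and Vishne [AV, Question 2.2] asked, and Shalev [Sh, Conjecture 4.2] conjectured, that these measures determine a word up to $\operatorname{Aut}(F)$; see also [PP, §8]. A word so determined is called *profinitely rigid*.

**Previous results.** The following words were known to be profinitely rigid.

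- Primitive words, by Puder and Parzanchevski [PP]. Other proofs are in [W2, GJ].
- The commutator of two basis elements, and powers of profinitely rigid words, by Hanany, Meiri and Puder [HMP].
- Surface words, by Wilton [W3], following work of Magee and Puder [MP] on compact groups.
- Surface words in a free factor, by Ascari and Fruchter [AF].

Jaikin-Zapirain, Souza and Zalesskii [JSZ] showed that profinite rigidity is preserved by adding a free factor to $F$. Singh [Si] studied the problem for tuples and subgroups, and showed that rigid words in complementary free factors form rigid tuples.

**New results.** We prove the conjecture in full.

**Theorem A.** *For $\mathbf u,\mathbf v\in F^m$ the following are equivalent.*

1. *They induce the same measure on $Q^m$ for every finite group $Q$.*
2. *They lie in the same $\operatorname{Aut}(\widehat F)$-orbit.*
3. *They lie in the same $\operatorname{Aut}(F)$-orbit.*

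The equivalence of (1) and (2) is known [HMP, Theorem 2.2; GJ, Proposition 3.2], and (3) clearly implies (2). The remaining implication is the case $s=1$ of the next theorem.

**Theorem B.** *Let $\mathbf u_1,\dots,\mathbf u_s,\mathbf v_1,\dots,\mathbf v_s$ be finite tuples in $F$. Suppose that some $\alpha\in\operatorname{Aut}(\widehat F)$ carries each $\mathbf u_j$ to an $\widehat F$-conjugate of $\mathbf v_j$. Then some $\varphi\in\operatorname{Aut}(F)$ carries each $\mathbf u_j$ to an $F$-conjugate of $\mathbf v_j$.*

Since $\operatorname{Aut}(\widehat F)$ is compact, every $\operatorname{Aut}(F)$-orbit in $F^m$ is therefore closed in the profinite topology. Theorem A also proves the compact-group version of the conjecture [MP], and shows that every finitely generated subgroup of $F$ is profinitely rigid in the sense of [Si].

**Method.** We start from the idea of Myasnikov and Roman'kov [MR]: a C-test word compresses a system of equations into one equation, losing only a conjugation. In §2 this replaces tuples by conjugacy classes of single elements.

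Those classes define a pattern of lines in a tree, and the rest of the paper compares this pattern with its profinite completion. The main new tool is the study of finitely supported elements in the closure of the module of cut sets. In §5 we use them to show that profinite isomorphisms of rigid patterns are discrete up to conjugacy. In §7 we use them to recover the edge groups of the JSJ decomposition. The pieces are assembled in §8.

## 2. Compressing tuples

Improving a construction of Ivanov [Iv], Lee [Le] found for each $m\ge2$ a word $W$ in $m$ letters with these properties in a non-cyclic free group $F$:

- $W(\mathbf a)=1$ if and only if $\mathbf a$ generates a cyclic group.
- If $W(\mathbf a)=W(\mathbf b)\neq1$, then the tuples $\mathbf a$ and $\mathbf b$ are conjugate.

**Proposition 2.1.** *It suffices to prove Theorem B when every tuple is a single nontrivial element.*

*Proof.* Discard tuples that generate the trivial group. If $\mathbf u_j$ generates an infinite cyclic group, replace it by a generator written as a word in $\mathbf u_j$, and replace $\mathbf v_j$ by the same word in $\mathbf v_j$. The original tuples consist of matching powers of these two elements.

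Otherwise neither tuple generates a cyclic group. Following [MR], replace them by $W(\mathbf u_j)$ and $W(\mathbf v_j)$. The hypothesis of Theorem B persists. If $\varphi(W(\mathbf u_j))=gW(\mathbf v_j)g^{-1}$ with $g\in F$, then
$$W(\varphi\mathbf u_j)=W(g\mathbf v_jg^{-1})\ne1,$$
so $\varphi\mathbf u_j$ is conjugate to $\mathbf v_j$. ∎

A *form* of a profinite group $G$ is a free subgroup $F$ of finite rank for which $\widehat F\to G$ is an isomorphism. Taking $G=\widehat F$ and $F'=\alpha^{-1}(F)$, we are left with the following statement.

**Theorem 2.2.** *Let $F,F'$ be forms of $G$. For $1\le j\le s$, let $w_j\in F$ and $w'_j\in F'$ be nontrivial and conjugate in $G$. Then some isomorphism $F\to F'$ takes each $w_j$ to an $F'$-conjugate of $w_j'$.*

## 3. Completions

Let $F$ be a form of $G$. Bars denote closures. Put $k=\mathbb F_2$ and $\Lambda=k[[G]]$. Fix a descending chain $(N_n)$ of open normal subgroups of $G$ with trivial intersection.

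For a profinite set $X$, we regard $k[[X]]$ as the space of finitely additive $k$-valued measures on clopen sets. The measures of finite support form $k[X]$, and we identify them with finite subsets of $X$.

We use three known facts.

- **(P1)** [Ha] Every finitely generated $K\le F$ is a free factor of a subgroup of finite index. Hence $\overline K=\widehat K$ and $\overline K\cap F=K$. In particular, if $K$ is dense then $K=F$.
- **(P2)** [WZ] For finitely generated $A,B\le F$, we have $\overline A\cap\overline B=\overline{A\cap B}$.
- **(P3)** [GJ, §5] On either side, $\Lambda$ is a directed union of projective $kF$-modules. In particular it is flat.

The *completion* of an $F$-set $S=\bigsqcup F/A_i$, with finitely many orbits and finitely generated stabilizers, is $\widehat S=\bigsqcup G/\overline{A_i}$. We have $S\subseteq\widehat S$ and $\Lambda\otimes_{kF}k[S]=k[[\widehat S]]$. For open $N\le G$, we have $N\backslash\widehat S=(N\cap F)\backslash S$. Graphs are completed by completing their vertex and edge sets.

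By flatness, the boundary map of the completion of a tree is injective on measures. In particular, such a completion contains no finite cycle.

**Lemma 3.1.**

(a) *Let $A,B\le F$ be finitely generated. If $\overline A\cap g\overline Bg^{-1}\ne1$, then $g\in\overline AF\overline B$.*

(b) *If no nontrivial element of $F$ fixes two points of $S$, then no nontrivial element of $G$ fixes two points of $\widehat S$.*

*Proof.* (a) Take $h\neq 1$ in the intersection and put $Z=\overline{\langle h\rangle}$. For some prime $q$ there is a surjection $Z\to\mathbb Z/q$, and it extends to an open subgroup. So for all sufficiently small open $O\supseteq Z$, the class of $h$ in $H_1(O;\mathbb Z/q)$ is nonzero. This class is a cycle in the Schreier graph $O\backslash G$.

Let $P_A,P_B$ be the sets of prefixes of finite symmetric generating sets of $A,B$. Approximating $h$ by elements of $A$ shows that the vertices of the cycle lie in the image of $\overline AP_A$. Approximating $g$ by elements of $F$, and $g^{-1}hg$ by elements of $B$, shows that they also lie in the image of $g\overline BP_B$. By compactness, $Z\overline AP_A=\overline AP_A$ meets $g\overline BP_B$.

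(b) Suppose $h\ne1$ fixes $s$ and $gt$, where $s,t\in S$. By (a), $gt=at'$ with $a\in G_s$ and $t'\in S$. Then $a^{-1}ha$ fixes $s$ and $t'$. By (P2), $t'=s$, so $gt=s$. ∎

The next lemma expresses the residual finiteness of finitely presented $kF$-modules; compare [RR].

**Lemma 3.2.** *If $J\le k[S]$ is a finitely generated submodule, then $\overline J\cap k[S]=J$.*

*Proof.* The module $M=k[S]/J$ is finitely presented, say on generators $m_i$. Let $0\ne m\in M$. Write $m$ and the defining relations as sums of terms $gm_i$ with $g\in F$. Let $E\subseteq M$ be the span of the $m_i$ and of all $g'm_i$, where $gm_i$ is such a term and $g'$ is a suffix of $g$.

Each basis letter $a$ gives an isomorphism $E\cap a^{-1}E\to aE\cap E$. Extend it to a linear automorphism of $E$. This makes $E$ a finite $kF$-module in which all the chosen terms keep their values. We obtain a homomorphism $M\to E$ that does not kill $m$. The composite $k[S]\to E$ extends continuously to $k[[\widehat S]]$ and kills $\overline J$. ∎

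## 4. Line patterns and cuts

A *pattern* $L$ for $F$ is a union of finitely many conjugacy classes of maximal cyclic subgroups. We call its elements *lines*. We write $F_\ell$ for the subgroup, and picture $\ell$ as its axis in a Cayley tree $T$. Distinct lines have no common end, and only finitely many lines pass through each vertex.

Put $X=\widehat L$. By Lemma 3.1(b), distinct stabilizers $G_x\cong\widehat{\mathbb Z}$ intersect trivially. Hence $G_x$ is the centralizer of each of its nontrivial elements. We identify $x$ with $G_x$.

Call $(F,L)$ and $(F',L')$ *companions* if $F,F'$ are forms of the same group $G$ and $\widehat L=\widehat{L'}$.

A finitely generated $K\le F$ has the induced pattern $L_K=\{\ell:K\cap F_\ell\ne1\}$. Lemma 3.1 and (P2) give
$$\widehat{L_K}=\{x\in X:\overline K\cap G_x\neq1\}.\tag{1}$$

Suppose that $F$ is non-cyclic. The *decomposition space* $D$ is obtained from $\partial T$ by identifying the two ends of each line. Following [Ca], the pair $(F,L)$ is:

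- *connected* if $D$ is connected;
- *rigid* if the complement in $D$ of any set of at most two points is connected;
- a *surface pair* if $F$ is the fundamental group of a compact surface and $L$ consists of its boundary subgroups.

The *Whitehead graph* at a vertex of $T$ has one vertex for each direction and one edge for each line through that vertex. We use the following classical fact; see [CM, Ca].

**(W)** A pair is connected if and only if $F$ does not split freely relative to $L$. In that case, for some basis, the Whitehead graph is connected and has no cut vertex.

For connected pairs we always use such a basis.

A $k$-valued function on a subset of $\partial T$ *cuts* a line if it is defined at both ends and takes different values there. For continuous $f:\partial T\to k$, let $\delta f\in k[L]$ be the finite set of lines it cuts. These sets are the *cuts*. They form a submodule $J\le k[L]$, which does not change on passing to a subgroup of finite index.

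The set $\delta(e)$ of lines through an edge $e$ is a cut. These cuts span $J$, so $J$ is finitely generated. For a connected pair, $\delta f=0$ only when $f$ is constant.

**Lemma 4.1.** *Let $(F,L)$ be connected. A continuous function on the boundary of a half-tree that cuts no line is constant. Consequently each $\delta(e)$ is a minimal nonempty cut.*

*Proof.* Suppose the function is non-constant. Choose a vertex as deep in the half-tree as possible such that the function is non-constant on the ends beyond it. The function is constant on each outgoing direction there. The Whitehead graph minus the incoming direction is connected, so some line joins two outgoing directions with different values. This is a contradiction.

If $\delta f\subseteq\delta(e)$, it follows that $f$ is constant on each side of $e$. ∎

**Lemma 4.2.** *Let $(F,L)$ be rigid.*

(a) *A locally constant function on $\partial T$ minus at most two points that cuts no line is constant.*

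(b) *Every nonempty cut has at least three lines.*

(c) *If $F$ acts on a tree with trivial or cyclic edge stabilizers, and every $F_\ell$ fixes a vertex, then $F$ has a fixed point.*

*Proof.* In (a) and (b), a counterexample would descend to a non-constant, locally constant function on $D$ minus at most two points.

If (c) fails, take an edge $e$ on the axis of a hyperbolic element, and let $E$ be its stabilizer. Fix a vertex $y$, and let $f(g)\in k$ record the side of $e$ on which $gy$ lies. The function $f$ changes along only finitely many $E$-orbits of edges of $T$. So it induces a locally constant function on $\partial T\setminus\partial E$, which separates the ends of the hyperbolic element.

Let $\ell$ be a line whose ends are not in $\partial E$, and let a generator $p$ of $F_\ell$ fix the vertex $s$. If $e$ separated $s$ from both $p^ny$ and $p^{n+1}y$, then $p$ would fix $e$. Hence both ends of $\ell$ receive the side of $s$. No line is cut, contradicting (a). ∎

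**Lemma 4.3.**

(a) *The closure $\overline J\subseteq k[[X]]$ depends only on $(G,X)$.*

(b) *If $Y\subseteq X$ is invariant under an open subgroup $N$, then every element of $\overline J\cap k[[Y]]$ is a limit of cuts contained in $Y$.*

(c) *Suppose $(F,L)$ is connected. A derivation from $F$ to a projective $kF$-module that is inner on every $F_\ell$ is inner.*

*Proof.* (a) Consider continuous maps $d:G\to\Lambda$ with $d(gh)=d(g)h+d(h)$. A basis $(a_j)$ of $F$ gives a basis $(d_j)$ of this left $\Lambda$-module, where $d_j(a_i)$ is $1$ for $i=j$ and $0$ otherwise. Choose representatives $x_i$ of the orbits in $X$ and topological generators $p_i$ of $G_{x_i}$. Put
$$\Delta d=\sum_i d(p_i)\,x_i\in k[[X]].$$
For $p\in G_x$ we have $d(gpg^{-1})gx=d(p)x$ and $d(p^\lambda)x=\lambda\, d(p)x$. Units of $\widehat{\mathbb Z}$ are odd, so $\Delta$ is independent of all choices.

Take the $p_i$ to be cyclically reduced words in $F$. Expanding $d_j(p_i)$ gives $\Delta d_j=\delta(e_j)$, where $e_j=[a_j^{-1},1]$. So the image of $\Delta$ is $\Lambda J=\overline J$.

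(b) Put $U=N\cap F$. The cuts contained in $Y$ form the kernel of the $kU$-homomorphism $J\to k[L\setminus Y]$. Tensor with the flat module $k[[N]]$, and note that $k[[N]]\otimes_{kU}J$ maps onto $\overline J$.

(c) By passing to direct summands and coordinates, and using the involution of $kF$, it suffices to treat $d=\sum b_jd_j$ with $b_j\in kF$. The hypothesis gives $\Delta d=0$. Thus every line crosses the finite edge set $\sum b_je_j$ an even number of times.

A function on the vertices of $T$ with this coboundary therefore has constant boundary values. So $\sum b_je_j$ is the coboundary of a finite vertex set $b\in kF$. This says that $d(g)=b(g-1)$. ∎

**Lemma 4.4.** *A connected pair is a surface pair if and only if $\overline J$ contains every two-element subset of $X$. In a surface pair, every cut has even size.*

*Proof.* In the universal cover of a surface, an arc joining two boundary lines gives a cut consisting of those two lines. The arcs dual to the edges of a spine give cuts spanning $J$. So $J$ consists exactly of the even subsets of $L$, and its closure contains all two-element subsets of $X$.

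Conversely, by Lemma 3.2 the condition on $\overline J$ makes every two-element subset of $L$ a cut. By (W) and Lemma 4.1, $|\delta(e)|=2$ for every $e$. The Whitehead graph is thus a cycle. Hence the mapping cylinder of the loops representing $L$ in the rose is a surface bounded by those loops. ∎

## 5. Rigid pairs

In this section $(F,L)$ is rigid. The central lemma says that a finite profinite set approximated by cuts almost contains a translate of an actual cut.

**Lemma 5.1.** *Let $C\subseteq X$ be finite, and suppose that $N_nC$ contains a nonempty cut for every $n$. Then there are $g\in G$ and a nonempty cut $\eta$ with $|\eta\setminus gC|\le1$.*

*Proof.* Choose non-constant $f_n$ with $\delta f_n\subseteq N_nC$. In a rooted tree, the *shadow* of a vertex is the set of ends whose rays from the root pass through it.

*Step 1: a limit function.* Root $T$. Choose a vertex as far from the root as possible on whose shadow $f_n$ is non-constant. Translate this vertex to $1$ by $g_n\in F$. Keep the name $f_n$ for the translated function, and call the translated root $o_n$. Then $\delta f_n\subseteq N_ng_nC$. After passing to a subsequence, $g_n\to g\in G$, and $o_n$ converges to a vertex or end $o$.

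Let $\zeta\ne o$ be an end, and let $t$ be the length of $[1,\zeta)\cap[1,o]$. For large $n$, the vertex at distance $2t+1$ along $[1,\zeta)$ is farther from $o_n$ than $1$ is. So $f_n$ is constant on its shadow, which is a fixed neighbourhood of $\zeta$.

A diagonal argument now gives a locally constant $f:\partial T\setminus\{o\}\to k$ with which a subsequence of the $f_n$ eventually agrees on each compact set. Each $f_n$ takes both values on the directions at $1$ pointing away from $o_n$. Hence $f$ is non-constant.

A line cut by $f$ lies in $N_ng_nC$ for arbitrarily large $n$, and therefore in $gC$. In particular, $f$ cuts only finitely many lines. If $o$ is a vertex, we are done.

*Step 2: extension over $o$.* Let $y_0,y_1,\dots$ be the ray from $1$ to $o$. Let $E_i$ be the set of ends that leave this ray at $y_i$. For large $i$, no cut line has an end in $E_i$. By Lemma 4.1, $f$ is then constant on each half-tree hanging off the ray at $y_i$.

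Suppose that $f$ is non-constant on $E_i\cup E_{i+1}$ for infinitely many $i$. Translate these vertices $y_i$ to $1$. Along a subsequence, the translated rays converge to a bi-infinite geodesic $\gamma$, and the translated functions converge to a non-constant, locally constant function on $\partial T\setminus\partial\gamma$.

This limit cuts no line, since otherwise $f$ would cut lines with ends in $E_i$ for arbitrarily large $i$. That contradicts Lemma 4.2(a).

So $f$ is constant near $o$ and extends continuously to $\partial T$. The extension cuts at most one further line, namely a line ending at $o$. ∎

A first consequence is a version of Wilton's local theorem [W1].

**Corollary 5.2.** *For all sufficiently small open normal $N$, every nonempty cut has at least two lines outside any given $(N\cap F)$-orbit in $L$.*

*Proof.* Apply Lemmas 5.1 and 4.2(b) with $C$ a single line, once for each of the finitely many $F$-orbits. They show that for small $N$, no nonempty cut lies in one $N$-orbit.

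Suppose a cut $\eta$ has exactly one line $\ell$ outside an orbit. Take $1\ne u\in N\cap F_\ell$. Then $\eta+u\eta$ lies in that orbit, so $u\eta=\eta$. A nontrivial power of $u$ then fixes every line of $\eta$. Hence $\eta=\{\ell\}$, contradicting Lemma 4.2(b). ∎

**Corollary 5.3.** *The space $\overline J\cap k[X]$ is spanned by $G$-translates of cuts.*

*Proof.* Let $C$ be a nonzero element. Lemmas 4.3(b) and 5.1 give a translate $\eta$ of a nonempty cut with $|\eta\setminus C|\le1$. Since $|\eta|\ge3$, we have $|C+\eta|<|C|$. Induct on $|C|$. ∎

Let $\mathcal Y$ be the abstract bipartite graph on $X\sqcup G/F$ in which $gF$ is joined to each point of $gL$.

**Lemma 5.4.** *The graph $\mathcal Y$ is a forest.*

*Proof.* For $x=g\ell$, let $A_x\subseteq\widehat T$ be the translate by $g$ of the closure of the axis of $\ell$. Its edges form finitely many $G_x$-orbits. For $x\ne y$, a $G_x$-orbit and a $G_y$-orbit meet at most once, because $G$ acts freely and $G_x\cap G_y=1$. So $A_x$ and $A_y$ share only finitely many edges.

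Suppose that $g_0F,x_1,g_1F,\dots,x_m,g_mF=g_0F$ is an embedded cycle. Choose vertices $a_i\in g_{i-1}F$ and $b_i\in g_iF$ of $A_{x_i}$. Taking a limit of segments of the axis gives a measure $z_i$ on the edges of $A_{x_i}$ with boundary $a_i+b_i$.

Join $b_i$ to $a_{i+1}$ by a finite path in $g_iT$, with indices modulo $m$. The sum of these paths and the $z_i$ has zero boundary, so it is zero. Hence $z_1$ has finite support. That support contains a finite path from $a_1$ to $b_1$, so $g_0F=g_1F$, a contradiction. ∎

**Theorem 5.5.** *If $(F,L)$ and $(F',L')$ are rigid companions, then $F'=gFg^{-1}$ and $L'=gL$ for some $g\in G$.*

*Proof.* Let $J'$ be the module of cuts of $(F',L')$, and let $e$ be an edge of its Cayley tree. By Lemma 4.3(a) and Corollary 5.3, $\delta(e)$ is a sum of translates of cuts of $(F,L)$. Each summand lies in a single component of $\mathcal Y$.

So the part of $\delta(e)$ in any one component belongs to $\overline{J'}\cap k[L']$, which is $J'$ by Lemma 3.2. By Lemma 4.1, all of $\delta(e)$ lies in one component. Since the Whitehead graphs are connected, all of $L'$ lies in one component $\mathcal Y_0$.

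Thus $F'$ acts on the tree $\mathcal Y_0$. Edge stabilizers are abelian, hence trivial or cyclic, and each line group fixes a vertex. By Lemma 4.2(c), $F'$ fixes a vertex. As $F'$ is non-abelian, this vertex is some $gF$.

Therefore $F'\le gFg^{-1}$, with equality by (P1). The patterns $L'$ and $gL$ for this group have the same completion, so they are equal. ∎

## 6. Transferring splittings

The next lemma uses the method of [GJ]. It is closely related to the relative splitting theorem of [JSZ].

**Lemma 6.1.** *Let $F$ and $F'=A_1*\dots*A_t$ be forms of $G$. Let $K\le F$ be finitely generated, with a pattern $M$ such that $(K,M)$ is connected. If each line group of $M$ is conjugate in $G$ into some $\overline{A_i}$, then so is $K$.*

*Proof.* Put $S=\bigsqcup F'/A_i$. By Bass–Serre theory and flatness, the kernel $I$ of the augmentation $k[[\widehat S]]\to k$ is isomorphic to $\Lambda^{t-1}$.

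Fix $v\in\widehat S$ and consider the derivation $c(g)=gv-v$ from $K$ to $I$. If $p_j$ generates a line group and fixes $v_j\in\widehat S$, then $c(p_j)=(p_j-1)(v-v_j)$. Take one $p_j$ for each orbit of lines. By (P3), $c(K)$ and the elements $v-v_j$ lie in a projective $kK$-submodule of $I$.

By Lemma 4.3(c), $c(g)=(g-1)b$ for some $b\in I$. So $\mu=v-b$ is a $\overline K$-invariant measure of total mass $1$. Choosing nested orbits of nonzero measure, we find $x\in\widehat S$ with $\mu(N_nx)\ne0$ for all $n$.

Let $Z\le\overline K$ be a closed subgroup isomorphic to the $2$-adic integers. Then $Z\cap N_n$ fixes a point of $N_nx$. Otherwise all its orbits in some finite quotient of $N_nx$ would have even size, forcing $\mu(N_nx)=0$. By Lemma 3.1(b), this fixed point is unique. It is therefore independent of $n$, and equals $x$.

Apply the same argument to $hZh^{-1}$ for $h\in\overline K$. It shows that $Z\cap N_n$ also fixes $h^{-1}x$. Hence $h^{-1}x=x$, and $K$ fixes $x$. ∎

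By (W), every pair has a decomposition $F=K_1*\dots*K_t*R$ with these properties: each line group is conjugate into some $K_i$, each $L_{K_i}$ is nonempty, and each $(K_i,L_{K_i})$ is connected unless $K_i$ is cyclic.

**Corollary 6.2.** *Given such decompositions of two companions, we have $t=t'$ and $\operatorname{rank}R=\operatorname{rank}R'$. After reordering, $\overline{K_i}$ is conjugate to $\overline{K_i'}$. In particular, a companion of a connected pair is connected.*

*Proof.* Each $K_i$ is conjugate into the closure of a factor of $F'$. This follows from Lemma 6.1, or directly if $K_i$ is cyclic. By Lemma 3.1(b) that factor is not $R'$, because $K_i$ contains a line group.

By symmetry we obtain $\overline{K_i}\le g\overline{K'_j}g^{-1}\le h\overline{K_l}h^{-1}$. Lemma 3.1(b) forces $l=i$ and equality throughout. Comparing ranks finishes the proof. ∎

A *block tree* for $(F,L)$ is a bipartite $F$-tree with finite quotient, one of whose vertex classes is $L$. The other vertices are called *blocks*. For each block $z$ we require that:

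- $F_z$ is finitely generated and non-cyclic;
- the neighbours of $z$ are exactly the lines of $L_{F_z}$;
- $(F_z,L_{F_z})$ is connected.

**Proposition 6.3.** *Let $(F,L)$ and $(F',L')$ be companions. For every block tree $\mathcal S$ of $(F,L)$, there is a block tree $\mathcal S'$ of $(F',L')$ with the same completion.*

*Proof.* Let $z$ be a block and put $V=F_z$. By (P1), $V$ is a free factor of some $U\le F$ of finite index. Give $U$ the pattern $U\cdot L_V$. Give $U'=F'\cap\overline U$ the pattern $L'\cap\overline UL_V$. These pairs are companions, and the first has a decomposition with $t=1$ and $K_1=V$.

By Corollary 6.2, there is a finitely generated $V'\le F'$ with $\overline{V'}=g\overline Vg^{-1}$ for some $g\in G$. It is connected relative to a subpattern of $L'_{V'}$, hence relative to $L'_{V'}$. By (P1), it is the stabilizer in $F'$ of $z'=gz\in\widehat{\mathcal S}$.

Do this for one block in each orbit. Let $\mathcal S'$ have as vertices $L'$ and the orbits $F'z'$, with $z'$ joined to $L'_{V'}$ equivariantly. By (1), in both completions a block $z$ is joined to $x\in X$ exactly when $G_z\cap G_x\ne1$. So $\widehat{\mathcal S'}=\widehat{\mathcal S}$, and in particular $\mathcal S'$ is a forest.

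For every open normal $N$, the graph $(N\cap F')\backslash\mathcal S'=(N\cap F)\backslash\mathcal S$ is connected. Hence $F'$ is transitive on the components of $\mathcal S'$, and the stabilizer $H$ of a component is dense. The group $H$ acts on that component with finite quotient and finitely generated stabilizers, so it is finitely generated. By (P1), $H=F'$. Thus $\mathcal S'$ is a tree. ∎

## 7. Recovering the JSJ edge groups

Proposition 6.3 transfers splittings over lines of the given pattern. We now show that the pattern can be enlarged to include the JSJ edge groups. We use Cashen's relative JSJ theorem [Ca, Theorem 4.25] in the following form.

**(JSJ)** For a connected pair $(F,L)$, there are a pattern $L^+\supseteq L$ and a block tree $\mathcal S$ for $(F,L^+)$ in which every block is rigid or a surface pair. Each line of $L^+\setminus L$ has valence at least two. If its valence is two, it is adjacent to a rigid block.

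To obtain this form, take the Bass–Serre tree of Cashen's bipartite decomposition, and let $L^+$ consist of $L$ and the cyclic vertex groups. Attach each line of $L$ that is not yet a vertex as a leaf at the block it fixes. The last condition can always be arranged, by gluing together any surfaces that meet at a valence-two line outside $L$.

Let $X^+=\widehat{L^+}$, and let $J^+$ be the module of cuts of $(F,L^+)$.

**Lemma 7.1.** *If $\mu\in\overline{J^+}$ has finitely supported restriction to $X$, then $\mu$ has finite support.*

*Proof.* Let $C\subseteq X$ be a set of $m\ge1$ points containing the support of the restriction.

*Step 1: finite quotients.* There are arbitrarily small open normal subgroups $N$ such that $U=N\cap F$ and $\Gamma=U\backslash\mathcal S$ satisfy the following.

1. Distinct edges at a line of $\mathcal S$ have distinct images in $\Gamma$.
2. For each rigid block $z$, every nonempty cut of that block has at least two lines outside any given $U_z$-orbit.
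3. The girth of $\Gamma$ exceeds $10m$.

Conditions 1 and 2 hold for all small $N$, by (P1) and Corollary 5.2. Given such a $U$, the map $U\to\pi_1(\Gamma)$ has kernel generated by the vertex stabilizers, so this kernel is normal in $F$. To obtain condition 3, replace $U$ by the preimage of a characteristic finite-index subgroup of $\pi_1(\Gamma)$ that contains no short cycle.

*Step 2: a small subgraph.* Let $B\subseteq\Gamma$ start as the image of $C$. Consider non-backtracking paths of length between $1$ and $9$ with endpoints in $B$ and no edge in $B$. While one exists, add a shortest one to $B$.

Each step adds at most eight vertices. By the girth bound, it joins two components. So the process stops within $m-1$ steps, and $B$ has at most $9m$ vertices.

The *height* of a vertex of $\Gamma$ is its distance from $B$. Vertices of $\mathcal S$ inherit heights. By construction, at a vertex of $\Gamma$ of height between $1$ and $4$, exactly one edge descends and all the others ascend.

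*Step 3: the claim.* Let $\eta\in J^+$ satisfy $\eta\cap L\subseteq NC$. We claim that its image in $k[U\backslash L^+]$ is supported in $B$.

Lines of $\eta$ of positive height are not in $L$. Also, the lines of $\eta$ adjacent to a block $z$ form a cut of that block, as one sees by restricting the defining function to $\partial F_z$.

Call a surface block *low* if its height is at most $2$. Call a line *exceptional* if it is of one of two types:

- Type I: its height is at most $1$.
- Type II: it is not in $L$, has height at least $2$ and valence two, and is adjacent to a low surface block.

A type II line has height $2$ or $3$, and descends to its surface neighbour. Its other neighbour is rigid and one level higher. So at a rigid block $z$ of positive height, every edge to an exceptional line lies over the unique descending edge. The exceptional neighbours of $z$ therefore lie in one $U_z$-orbit.

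Consider the finite subforest of $\mathcal S$ spanned by the non-exceptional lines of $\eta$ and their neighbours other than low surface blocks. Every vertex has valence at least two in this forest:

- Such a line has at most one low surface neighbour, by condition 1 and the uniqueness of descending edges. It has valence at least two in $\mathcal S$, and at least three if it has such a neighbour.
- A rigid block in the forest has positive height. By condition 2 it is adjacent to at least two non-exceptional lines of $\eta$.
- A surface block in the forest has height at least $3$, so it has no exceptional neighbour. By Lemma 4.4 it is adjacent to at least two lines of $\eta$.

The forest must therefore be empty, so every line of $\eta$ is exceptional. By condition 2, no rigid block of positive height is adjacent to a line of $\eta$. This excludes type II. Thus all lines of $\eta$ have height at most $1$.

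Suppose a line of $\eta$ lies over a vertex $y\in\Gamma$ of height $1$. Since $y$ has valence at least two, it has an ascending edge $e$. This edge leads to a block $z$ of height $2$, which must be a surface block.

Each line of $\eta$ adjacent to a lift of $z$ is joined to it by a lift of $e$. Each line over $y$ lies on exactly one lift of $e$. So the number of lines of $\eta$ over $y$ is a sum of sizes of cuts in surface blocks, and is even. This proves the claim.

*Step 4: the limit.* Apply Lemma 4.3(b) with $Y=NC\cup(X^+\setminus X)$. By the claim, the image of $\mu$ in $k[N\backslash X^+]$ has at most $9m$ points.

Along a descending chain of such $N$ with trivial intersection, these numbers are non-decreasing, so they stabilize. From then on, the supports project bijectively onto one another. Hence $\mu$ is a finite sum of points. ∎

**Proposition 7.2.** *Let $(F',L')$ be a companion of the connected pair $(F,L)$. Then there is a pattern $L'^+\supseteq L'$ such that $(F',L'^+)$ is a companion of $(F,L^+)$.*

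*Proof.* Let $(a_j)$ be a basis of $F'$, with associated derivations $d_j$. Let $\Delta^+$ be the map of Lemma 4.3 for $X^+$. The restriction of $\Delta^+d_j\in\overline{J^+}$ to $X$ is a cut of $(F',L')$, so it is finite. By Lemma 7.1, $\Delta^+d_j$ has finite support.

Let $x\in L^+\setminus L$, and let $c$ generate $F_x$. Then $\nu_j=d_j(c)x$ lies in the ordinary permutation module $k[Gx]$. The $\nu_j$ are not all zero, because the $d_j$ generate all derivations and some cut contains $x$. The identity $c-1=\sum(a_j-1)d_j(c)$ gives
$$\sum_j(a_j-1)\nu_j=0.$$

The elements $a_j-1$ freely generate the augmentation ideal of $kF'$ as a right module. So a free left $kF'$-module admits no nontrivial relation of this kind. Hence $F'$ does not act freely on $Gx$.

Some conjugate of $G_x$ therefore contains an element $1\ne c'\in F'$. That conjugate is the centralizer of $c'$ in $G$, which is the closure of the maximal cyclic subgroup of $F'$ containing $c'$. Add the conjugacy class of this subgroup to $L'$, once for each orbit in $L^+\setminus L$. ∎

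## 8. Assembly

**Lemma 8.1.** *A companion of a surface pair is a surface pair. A companion of a rigid pair is rigid.*

*Proof.* The companion is connected by Corollary 6.2. The first assertion then follows from Lemmas 4.3(a) and 4.4.

Suppose $(F,L)$ is rigid and its companion $(F',L')$ is not. By the first assertion, $(F',L')$ is not a surface pair. So its JSJ tree has more than one block. Propositions 7.2 and 6.3 give a block tree with more than one block for $F$, relative to a pattern containing $L$.

The group $F$ fixes no line of this tree. It fixes no block either, since otherwise the non-cyclic stabilizer of a second block would fix a line between the two. This contradicts Lemma 4.2(c). ∎

Thus Theorem 5.5 holds as soon as one of the two pairs is rigid.

Given companions, choose in each orbit $i\in G\backslash X$ a line of $L$ and a line of $L'$, with generators $p_i$ and $p_i'$. There is a unique *exponent* $\lambda_i\in\widehat{\mathbb Z}^\times$ such that $p_i$ is conjugate in $G$ to $(p_i')^{\lambda_i}$.

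**Theorem 8.2.** *Let $(F,L)$ and $(F',L')$ be connected companions, and suppose that some $\lambda_i$ is $\pm1$. Then every $\lambda_i$ is $\pm1$, and some isomorphism $F\to F'$ takes each $p_i$ to a conjugate of $(p'_i)^{\lambda_i}$.*

*Proof.* The statement does not depend on the choice of lines and generators.

*Rigid pairs.* Conjugation by the element given by Lemma 8.1 and Theorem 5.5 is the required isomorphism.

*Surface pairs.* By Lemma 8.1, the two pairs come from surfaces $\Sigma$ and $\Sigma'$. These have the same Euler characteristic and the same number of boundary components. Each is orientable exactly when the quotient of $G^{\mathrm{ab}}$ by the images of the $G_x$ is torsion-free. So they are homeomorphic.

Suppose they are orientable, and choose the $p_i$ and $p'_i$ according to boundary orientations. In $G^{\mathrm{ab}}$ we have $\sum\lambda_ip_i'=\sum p_i=0$. The only relations among the $p_i'$ are the multiples of their sum. So all the $\lambda_i$ are equal. If their common value is $\pm1$, take a homeomorphism that matches the boundary components and preserves or reverses orientation accordingly.

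Suppose they are non-orientable. Let $N\le G$ be the index-two subgroup given by the orientation cover of $\Sigma$. It contains every $G_x$. The pairs $(N\cap F,L)$ and $(N\cap F',L')$ are companions and are orientable surface pairs. Up to sign, every $\lambda_i$ is one of their exponents. So the $\lambda_i$ agree up to sign, and all are $\pm1$.

Any permutation of the boundary components of a non-orientable surface, with any choice of their orientations, is realized by a homeomorphism. This gives the required isomorphism.

*The general case.* Propositions 7.2 and 6.3 give a block tree $\mathcal S'$ for $(F',L'^+)$ with the same completion as the JSJ tree $\mathcal S$. So $F$ and $F'$ are fundamental groups of graphs of groups over the same finite connected graph $G\backslash\widehat{\mathcal S}$. Extend the notation $p_i,p_i',\lambda_i$ to the enlarged patterns.

After conjugation in $G$, corresponding blocks are companions, by (1). Their orbits of lines correspond to the incident edges of the quotient graph.

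Consider an edge ending at the line orbit $i$. Its two edge groups are generated by conjugates of $p_i^n$ and $(p_i')^n$ with the same $n$, namely the index of the profinite edge stabilizer in the profinite line stabilizer. So the exponent of this edge, computed within its block, is $\lambda_i$.

By the two cases already proved, if one exponent at a block is $\pm1$, then all exponents at that block are $\pm1$. Since the graph is connected, every $\lambda_i$ is $\pm1$.

At each line vertex, use the isomorphism $p_i\mapsto(p_i')^{\lambda_i}$. At each block, use the isomorphism from the rigid or surface case. These maps agree on every edge group, up to conjugation in the adjacent vertex groups. They therefore define an isomorphism of graphs of groups. The induced isomorphism $F\to F'$ has the required property. ∎

**Proof of Theorem 2.2.** Let $L$ and $L'$ be the patterns generated by the maximal cyclic subgroups containing the $w_j$ and the $w_j'$. Both completions consist of the conjugates of the centralizers $C_G(w_j)$. So the two pairs are companions.

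For each $j$ there are an orbit $i$ and nonzero integers $n,n'$ such that $w_j$ is conjugate in $F$ to $p_i^n$, and $w_j'$ is conjugate in $F'$ to $(p_i')^{n'}$. Then $\lambda_in=n'$ in $\widehat{\mathbb Z}$. Since $\lambda_i$ is a unit, $n'=\pm n$, and hence $\lambda_i=\pm1$. It remains to find an isomorphism taking each $p_i$ to a conjugate of $(p'_i)^{\lambda_i}$.

Match the free decompositions of the two pairs by Corollary 6.2. After conjugation in $G$, matched factors are companions, with the exponents inherited from the whole pairs. On each connected factor, use Theorem 8.2. Each cyclic factor $K_l$ is generated by a conjugate of some $p_i$; send this generator to the conjugate of $(p_i')^{\lambda_i}$ that generates $K_l'$. Choose any isomorphism $R\to R'$. The free product of these maps is the required isomorphism. ∎

By Proposition 2.1, this proves Theorem B, and hence Theorem A.
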